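\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\bZ{{\mathbb Z}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\cO{{\mathcal O}}
\newcommand\cU{{\mathcal U}}
\newcommand\cE{{\mathcal E}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fp{{\mathfrak p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{re}[theorem]{Remark}
\newenvironment{remark}{\begin{re}\em}{\end{re}}

\begin{document}

\title{RATIONAL POINTS ON SPECIAL ELLIPTIC SURFACES: POTENTIAL DENSITY IN KODAIRA DIMENSION ONE}
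\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Campana's conjecture ([C04]) predicts that the rational points of a smooth projective variety over a number field are potentially dense if and only if the variety is special. One half of it is an obstruction. For surfaces with many multiple fibres, this half is reduced in [C05] to an orbifold Mordell conjecture. The latter follows from the $abc$ conjecture (see [BCJW26]), hence from Vojta's conjecture, of which a proof has just been announced ([OAI26]; it is not used here).

The other half asks for the construction of rational points when no such obstruction exists. For surfaces of Kodaira dimension one, it is open even for the simplest examples:
$$S_d:\qquad d(t)\,y^2=f(x),$$
where $E:y^2=f(x)$ is an elliptic curve and $d$ is a separable polynomial of degree at least $5$. These surfaces are simply connected, have no multiple fibre, and are special. The problem is to find a {\it single} number field over which infinitely many fibres have positive rank.

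For elliptic $K3$ surfaces, this is done in [BT00] by means of multisections of genus $0$. That method cannot be expected to go much further: a very general elliptic surface with a section and $p_g\geq 2$ has no other horizontal rational curve ([U17]). Root numbers ([R93]) and descent ([CSS98]) apply in any degree, but they produce points only under the parity conjecture or the finiteness of Tate-Shafarevich groups.

We prove here, unconditionally, that {\it the rational points of $S_d$ are potentially dense if the roots of $d$ are totally real and $j(E)$ is totally real and not an algebraic integer, whatever the degree of $d$}. For $d\in\bQ[t]$, the hypothesis says only that all roots of $d$ are real, which is a non-empty open condition in each degree. We also treat elliptic surfaces over $\bQ$, isotrivial or not, which have a torsion section and whose singular fibres lie over rational points. Under Schinzel's hypothesis, this last restriction can be dropped. The unconditional results hold over bases of any dimension (see \ref{main} and \ref{schinzel}).

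The points are Heegner points. The non-vanishing theorems of Cornut and Vatsal ([CV07]) provide a point of infinite order on each fibre, over a field which depends on the fibre. Our main step (\ref{twist} and \ref{congr}) is a non-vanishing theorem in which the field depends only on the {\it number} of variable bad primes, provided they lie in a suitable congruence class. If the fibre had rank zero, a fixed rational function on a modular or Shimura curve in characteristic $p$ would take the same value at more points than its degree allows. Fibres with a bounded number of bad primes are then supplied by the theorem of Green-Tao-Ziegler and its extension to number fields by Kai.

Several ideas are borrowed. The $p$-adic function of \S\ref{ord} is the depleted primitive of [BDP13] and [LZZ18]. Its congruences are used to detect Heegner points by Kriz and Li ([KL19]), who need the Euler factors to be units. Here they are not units, and we bound their effect as is done for $\lambda$-invariants in [GV00]. Functions in characteristic $p$ are used to limit the number of torsion Heegner points in [BP09]. The comparison modulo $2$ of a twisted trace with an ordinary one is in the tradition of Heegner and Birch (see [T14], whose results can be applied to special cases of \ref{main}). Prime values of linear forms are used to control ranks in [KP24].

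The conjecture itself is not settled. We say nothing about polynomials $d$ with non-real roots, nor about general elliptic or $K3$ surfaces.

\tableofcontents

\section{Elliptic fibrations with a section}

\subsection{Potential density, special varieties}

The rational points of a variety $X$ over $\bar\bQ$ are {\it potentially dense} if $X(K)$ is Zariski dense for some number field $K$ over which $X$ is defined. This is a birational property. A smooth projective variety is {\it special} if it has no fibration of general type in the orbifold sense ([C04]).

Let $\cE\to V$ be an elliptic scheme over a dense open subset $V$ of $\bP^m$, $m\geq 1$. Since it has a section, it has no multiple fibre on any model, and the smooth projective models of $\cE$ are special. Campana's conjecture thus predicts potential density. It is enough to find $K$ such that $\cE_x(K)$ is infinite for a Zariski dense set of $x\in V(K)$.

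We write $E^d$ for the quadratic twist of $E$ by $d$. If $\sqrt d\notin K$, then $E^d(K)$ is the group of points of $E(K(\sqrt d))$ whose sign is changed by the conjugation.

\subsection{Statement of the results}

\begin{theorem}\label{main}
Let $L_1,\dots,L_n$ be pairwise non-proportional linear forms on $\bP^m$, with $n\geq 1$. Let $V$ be the complement of their zeros, and $\cE\to V$ an elliptic scheme. The rational points of $\cE$ are potentially dense in each of the following cases.

1. The integer $n$ is even, the coefficients of the $L_i$ are totally real algebraic numbers, and $\cE$ is the twist by $L_1\cdots L_n$ of a constant curve $E$, where $j(E)$ is totally real and is not an algebraic integer.

2. The integer $n$ is even, the $L_i$ are defined over $\bQ$, and $\cE$ is the twist by $L_1\cdots L_n$ of any elliptic curve $E$ over $\bQ$.

3. The $L_i$ and $\cE$ are defined over $\bQ$, and $\cE$ has a non-zero torsion section over $\bQ$.
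\end{theorem}

Taking $m=1$, and adding the point at infinity when the degree is odd, we get:

\begin{corollary}
Let $E:y^2=f(x)$ be an elliptic curve over $\bQ$ with $j(E)\notin\bZ$, and let $d\in\bQ[t]$ be a non-constant separable polynomial whose roots are all real. Then the surface $d(t)y^2=f(x)$ has potentially dense rational points.
\end{corollary}

\begin{remark}
If $d$ has degree $2\gamma+1$ or $2\gamma+2$, this surface has $2\gamma+2$ fibres of type $I_0^*$. So $p_g=\gamma$, and $\kappa=1$ as soon as $\gamma\geq 2$. It is birational to $(C\times E)/\pm 1$, where $C$ is the hyperelliptic curve of genus $\gamma$ defined by $d$. By Faltings' theorem, the rational points of the double cover $C\times E$ are then never dense.
\end{remark}

\begin{example}
Let $d\in\bQ[t]$ be a product of linear factors. The third case applies to the non-isotrivial surfaces $d(t)y^2=x(x-1)(x-t)$, and to the surfaces $y^2=x^3+d(t)x$ and $y^2=x^3+d(t)^2$.
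\end{example}

\begin{theorem}\label{schinzel}
Assume Schinzel's hypothesis. Then every elliptic surface over $\bP^1_{\bQ}$ with a zero section and a non-zero torsion section, both defined over $\bQ$, has potentially dense rational points.
\end{theorem}

Both theorems are proved in \S\ref{end}.

\section{Ring class groups}\label{groups}

\subsection{Primes whose class has large order}

Let $F$ be a totally real number field and $k/F$ a totally imaginary quadratic extension. A hat denotes finite adeles, $v$ runs over the primes of $F$, and $\varpi_v$ is a uniformizer. Fix a compact open subgroup $W=\prod_vW_v$ of $\hat k^\times$. Call $v$ {\it good} if it splits in $k$ and $W_v=\cO_{k,v}^\times$. For such a prime we identify $k_v$ with $F_v\times F_v$.

For a good prime $\ell$, let $W(\ell)$ be the group of $w\in W$ whose component $(w_1,w_2)$ at $\ell$ satisfies $w_1\equiv w_2 \bmod \ell$. We consider the finite abelian groups
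$$\Gamma_1:=\hat k^\times/k^\times\hat F^\times W,\qquad \Gamma_\ell:=\hat k^\times/k^\times\hat F^\times W(\ell).$$
The kernel $I_\ell$ of $\Gamma_\ell\to\Gamma_1$ is the image of $\cO_{k,\ell}^\times$. It is a quotient of $(\cO_F/\ell)^\times$, and so is cyclic. For a good prime $q\neq\ell$, let $\sigma_q\in\Gamma_\ell$ be the class of $(\varpi_q^{-1},1)\in k_q^\times$. Exchanging the two factors of $k_q$ replaces $\sigma_q$ by its inverse.

\begin{definition}
Let $\fm$ be a non-zero ideal of $\cO_F$ and $\ell\nmid 2\fm$ a prime. An element $q\in\cO_F$ is {\em $(\fm,\ell)$-admissible} if it is totally positive, generates a prime ideal, is congruent to $1$ modulo $\fm$, and is not a square modulo $\ell$.
\end{definition}

The class $\sigma_q$ is not determined by congruences on $q$. Congruences can nevertheless force its order to be large:

\begin{lemma}\label{order}
There is an ideal $\fm$ with the following property. For every $b\geq 1$ there are infinitely many good primes $\ell$ such that, for each $(\fm,\ell)$-admissible $q$, the prime $(q)$ is good and the order of $\sigma_q$ in $\Gamma_\ell$ is divisible by $2^b$.
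\end{lemma}

Any non-zero multiple of $\fm$ then has the same property.

{\bf Proof:} Choose a finite set $S$ of primes which contains those ramified in $k$ and those with $W_v\neq\cO_{k,v}^\times$, and such that the rings of $S$-integers of $F$ and of $k$ are principal. Take $\fm$ divisible by the primes of $S$ and by the finite part of the conductor of $k/F$. By class field theory, admissible elements split in $k$, and so generate good primes.

Put $J:=\prod_{v\in S}k_v^\times\times\prod_{v\notin S}\cO_{k,v}^\times$. Then $\hat k^\times=k^\times J$ and $\hat F^\times=F^\times(J\cap\hat F^\times)$. The group $\Lambda:=k^\times\cap J$ of $S$-units is finitely generated. Let $\ell\nmid 2\fm$ be any of the infinitely many primes which split completely in the extension of $k$ generated by all $2^b$-th roots of elements of $\Lambda$. There is then a character $\rho$ of $(\cO_F/\ell)^\times$ of order $2^b$. For $t\in J$ with component $(t_1,t_2)$ at $\ell$, put
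$$\psi(t):=\rho(t_1/t_2).$$
This character is trivial on $\Lambda$, on $J\cap\hat F^\times$ and on $W(\ell)$. It thus defines a character of $\Gamma_\ell$ of order $2^b$.

Let $q$ be admissible, and let $\alpha\in k$ generate, over the $S$-integers, the prime above $q$ given by the first factor of $k_q$. The idele $\alpha\cdot(\varpi_q^{-1},1)$ lies in $J$, so $\psi(\sigma_q)=\rho(\alpha_1/\alpha_2)$. Therefore $\psi(\sigma_q)^{2^{b-1}}$ is the Legendre symbol modulo $\ell$ of $\alpha_1\alpha_2=N_{k/F}\alpha$. This norm is the product of $q$ by an element of $\Lambda$, and the latter is a square modulo $\ell$. The symbol is thus $-1$, and $\psi(\sigma_q)$ has order $2^b$.

\subsection{Products of Euler factors}

\begin{lemma}\label{euler}
Let $p$ be a prime number, $n,\delta\geq 1$ integers, and $p^e>2n$. Let $b$ be large enough in terms of $p^e$, $\delta$ and $\vert\Gamma_1\vert$. Let $\sigma_1,\dots,\sigma_n\in\Gamma_\ell$ have orders divisible by $2^b$, and let $P_1,\dots,P_n\in\bF_p[T]$ have degree at most $2$ and non-zero constant term. Then there is $\tau\in I_\ell$ such that:

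1. $(\tau-1)^{2n}$ is a multiple of $\prod_iP_i(\sigma_i)$ in $\bF_p[\Gamma_\ell]$.

2. The order of $\tau^{p^e}$ is greater than $\delta$.
\end{lemma}

{\bf Proof:} Let $\mu$ be the product of $(p^2-1)\vert\Gamma_1\vert$ by the odd part of $\vert\Gamma_\ell\vert$. The elements $\sigma_i^\mu$ lie in the $2$-Sylow subgroup of $I_\ell$, and have order at least $2^b/((p^2-1)\vert\Gamma_1\vert)$. This subgroup is cyclic, so the groups they generate are nested. Let $\tau$ generate the smallest one. Then $\tau-1$ is a multiple of each $\sigma_i^\mu-1$. The roots of $P_i$ lie in $\bF_{p^2}^\times$, so $P_i$ divides $(T^\mu-1)^2$. This gives the first assertion. The second holds as soon as $2^b>\delta p^e(p^2-1)\vert\Gamma_1\vert$.

\section{A function on the ordinary locus}\label{ord}

\subsection{Canonical subgroups}

Fix embeddings of $\bar\bQ$ in $\bC$ and $\bC_p$. Let $\fp$ be the induced prime of $F$, and $\nu$ the cardinality of its residue field. We use two kinds of projective curves $Y$.

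\medskip
(M) $F=\bQ$, and $Y=X_0(M)$ with $p\nmid M$.

(S) $F\neq\bQ$, and $Y$ is the Shimura curve over $F$ with complex points
$$B^\times\backslash\big((\bC-\bR)\times\hat B^\times\big)/U.$$
Here $B$ is a quaternion algebra split at $\fp$ and at exactly one real place, and $U=\prod U_v$ is compact open, with $U_\fp=GL_2(\cO_\fp)$, and sufficiently small away from $\fp$. Points are written $[z,\beta]$. For fixed $z$, the geometric component of $[z,\beta]$ depends only on the reduced norm of $\beta$ modulo that of $U$.

\medskip
Let $Y_c\to Y$ be the covering of level $\Gamma_0(\fp^c)$, $c\geq 0$. We recall the following facts from [Kat73] and [KM85] in case (M), and from [Car86] in case (S) (see also [LZZ18, \S 2]).

\medskip
{\bf O1.} The curve $Y$ has a smooth projective model over $\cO_\fp$. The points whose reduction is not supersingular form an affinoid $\cU$ over $\bC_p$. Its residue classes are open discs. Its connected components correspond to the geometric components of $Y$, and have smooth irreducible reduction.

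{\bf O2.} The canonical subgroup of level $\fp^c$ defines a section $s:\cU\to Y_c$. The quotient by the canonical subgroup of level $\fp$ defines a finite flat map $\Phi:\cU\to\cU$ of degree $\nu$, which is \'etale in case (S). Its reduction is radicial, so each fibre of an iterate $\Phi^j$ lies in one residue disc.

{\bf O3.} The Hecke maps away from $\fp$ extend to the smooth models, and commute with $s$ and $\Phi$. In case (S), the image under $s$ of the fibre of $\Phi^j$ through $[z,\beta]$ consists of points $[z,\beta\gamma]$, with $\gamma$ in a compact subset of $GL_2(F_\fp)$ depending only on $c$ and $j$. The same elements $\gamma$ describe the fibre through $[z,\beta\beta']$ if $\beta'_\fp=1$.

{\bf O4.} If $\omega$ is the pull-back by $s$ of an eigenform on $Y_c$ which is new at $\fp$ and has trivial central character, then $\Phi_*\omega=a_\fp\omega-\epsilon\Phi^*\omega$. Here $a_\fp$ is the eigenvalue at $\fp$, and $\epsilon$ is $1$ if $c=0$ and $0$ otherwise.

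{\bf O5.} If $\fp$ splits in $k$, the points with complex multiplication by $k$ and conductor prime to $\fp$ lie in $\cU$. They are the canonical lifts of their reductions, so distinct ones have distinct reductions.

\subsection{The depleted primitive}

Let $E$ be an elliptic curve with invariant differential $\omega_E$, and $\varphi:Y_c\to E$ a morphism. Over $\bC_p$, either $E$ has good reduction or it is a Tate curve. Let $E^0$ be the kernel of reduction in the first case, and the image of the units congruent to $1$ in the second. It is a subgroup isomorphic to an open disc. The primitive $\log:E^0\to\bC_p$ of $\omega_E$ is an analytic homomorphism, whose kernel is the torsion subgroup.

Put $\omega:=s^*\varphi^*\omega_E$. For $x\in\cU$, define
$$g(x):=\frac1\nu\sum_{\Phi(y)=\Phi(x)}\int_y^x\omega .$$
The sum is taken with multiplicities, and the integrals are computed in the residue disc of $x$.

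\begin{proposition}\label{g}

1. If $x,y$ lie in the same residue disc, then $\varphi(sx)-\varphi(sy)\in E^0$, and its logarithm is $\int_y^x\omega$.

2. The function $g$ is rigid analytic on $\cU$, and $dg=\omega-\nu^{-1}\Phi^*\Phi_*\omega$.

3. Every linear relation between the Hecke translates of $\omega$ away from $\fp$ is also satisfied by $g$.
\end{proposition}

{\bf Proof:} Let $D$ be a closed disc containing $x$ and $y$. If $E$ has good reduction, $\varphi\circ s$ extends to a formal model of $D$ whose special fibre is connected and has rational components. This fibre is contracted to a point of the reduction of $E$. If $E$ is a Tate curve, $\varphi\circ s$ lifts to an invertible function on $D$, and such a function is a constant times a function congruent to $1$. In both cases $D$ is mapped into a coset of $E^0$, which gives assertion 1.

Since $\Phi$ is finite and flat, the formula
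$$h(x):=\sum_{\Phi(y)=\Phi(x)}\big(\varphi(sx)-\varphi(sy)\big)$$
defines an analytic map $\cU\to E$. Its image lies in $E^0$, and
\begin{equation}\label{log}
g=\nu^{-1}\log\circ\, h .
\end{equation}
So $g$ is analytic. If $\Psi$ is a primitive of $\omega$ on a residue disc, then $g=\Psi-\nu^{-1}\Phi^*\Phi_*\Psi$ on that disc, which gives $dg$. Assertion 3 follows from O3, the definition of $g$ being linear in $\omega$.

\section{Quadratic twists over totally real fields}

\begin{theorem}\label{twist}
Let $E$ be an elliptic curve over a totally real field $F$, such that $j(E)$ is not an algebraic integer. After replacing $F$ by a suitable finite totally real extension, the following holds for every $n\geq 1$. There exist an ideal $\fm$, a prime $\ell$ and a number field $K\supset F$ such that $E^d(K)$ is infinite whenever $d=q_1\cdots q_n$, where the $q_i$ are $(\fm,\ell)$-admissible and generate distinct ideals.
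\end{theorem}

The proof occupies this section. We take $p=2$.

\subsection{The parametrization}

Enlarging $F$, we may assume that $E$ is modular (potential modularity; see Wintenberger's appendix to [Nek09]). We then pass to a totally real quadratic extension in which the primes above $2$ split. The curve remains modular by cyclic base change, and $[F:\bQ]$ is now even. Choose a prime $v_0$ at which $j(E)$ is not integral, and a prime $\fp\neq v_0$ above $2$. Let $B$ be the quaternion algebra ramified at $v_0$ and at all real places but one.

The automorphic representation of $E$ is a twist of the Steinberg representation at $v_0$, so it transfers to $B$. By [YZZ13, \S 3.2], there are a curve $Y$ of type (S), an integer $c$, and an $F$-morphism $\varphi:Y_c\to E$, non-constant on every geometric component, such that $\varphi^*\omega_E$ belongs to this representation and is new at $\fp$. By \ref{g}, the function $g$ is invariant under $\hat F^\times$. For almost all $v$, it also satisfies $T_vg=a_vg$, where $a_v\in\bZ$ is the trace of Frobenius of $E$.

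\begin{lemma}\label{nonconst}
The function $g$ is not locally constant.
\end{lemma}

{\bf Proof:} Otherwise $\omega=\nu^{-1}\Phi^*\Phi_*\omega$. By O4, we get $\omega=R(\Phi^*)\omega$ for a polynomial $R$ without constant term. Iterating, $\omega$ is for every $j$ the pull-back by $\Phi^j$ of an analytic form on $\cU$. Its primitive on a residue disc is therefore constant on the fibres of $\Phi^j$. By \ref{g}, the point $\varphi(sx)-\varphi(sy)$ is torsion whenever $\Phi^j(x)=\Phi^j(y)$.

Take for $x$ a point as in O5, with complex multiplication by some field $k$. By O2 and O3, the $\nu^j$ points $sy$ are distinct and have complex multiplication by $k$. They are thus defined over $k^{ab}$. The curve $E$ has no complex multiplication, so the torsion of $E(k^{ab})$ is finite by Serre's open image theorem ([S72]). For large $j$ this is impossible, because $\varphi$ is finite.

\medskip
Choose a point in each component of $\cU$, and let $g_0$ be the locally constant function which agrees with $g$ at these points. By the lemma, there is $\lambda\in\bC_2^\times$ such that $\lambda(g-g_0)$ has supremum norm $1$. This has two consequences.

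\medskip
{\bf N1.} If $x,x'\in\cU$ lie in the same component, then $\vert\lambda g(x)-\lambda g(x')\vert\leq 1$.

{\bf N2.} On some component $\cU^0$, the reduction $G$ of $\lambda(g-g_0)$ is non-zero. Since it vanishes at a point, it is not constant. We denote by $\delta$ its degree.

\subsection{The field $K$}

Choose a totally imaginary quadratic extension $k/F$ in which $\fp$ splits and $v_0$ is inert. Embed it in $B$, and let $z_0\in\bC-\bR$ be a fixed point of $k^\times$. By weak approximation, there is $\beta_0\in\hat B^\times$ such that $[z_0,\beta_0]$ has conductor prime to $\fp$ and lies in $\cU^0$. We apply \S\ref{groups} to $W:=\hat k^\times\cap\beta_0U\beta_0^{-1}$.

Let $\Sigma$ be a finite set of primes containing $v_0$ and those above $2$. We take it so large that, for $v\notin\Sigma$, the group $U_v$ is the unit group of a maximal order containing $\cO_{k,v}$, the relation $T_vg=a_vg$ holds, and $\beta_{0,v}\in U_v$. We may then assume that $\beta_{0,v}=1$ for these $v$. If $v\notin\Sigma$ splits in $k$, we identify the maximal order with $M_2(\cO_v)$ so that $k_v$ is the diagonal, and put
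$$n_v(\xi):=\begin{pmatrix}1&\xi/\varpi_v\\0&1\end{pmatrix},\qquad \xi\in\cO_v .$$
The class of this matrix modulo $U_v$ depends only on $\xi \bmod v$.

Fix $2^e>2n$, then $b$ as in \ref{euler}, then $\fm$ and $\ell\notin\Sigma$ as in \ref{order}. We take $\fm$ so divisible that every element congruent to $1$ modulo $\fm$ is the square of a unit at each $v\in\Sigma$. For $t\in\hat k^\times$, put
$$\beta(t):=t\,\beta_0\,n_\ell(1),\qquad x(t):=[z_0,\beta(t)].$$
We have $\hat k^\times\cap\beta(t)U\beta(t)^{-1}=W(\ell)$. Hence $x(t)=x(t')$ exactly when $t/t'\in k^\times W(\ell)$, and
$$u(t):=\lambda g(x(t))$$
is a function on $\Gamma_\ell$.

Let $\Theta\subset GL_2(F_\fp)$ be the compact set of O3 for $j=1$, and $U'\subset U$ the level of $Y_c$. By shrinking the factor of $W(\ell)$ at $\fp$ only, we obtain an open subgroup $W'$ contained in $\beta(t)\gamma U'(\beta(t)\gamma)^{-1}$ for all $t$ and all $\gamma\in\Theta$. Let $K$ be the finite abelian extension of $k$ which corresponds to $k^\times W'$. It does not depend on $d$.

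\subsection{Twisted sums}

Let $d=q_1\cdots q_n$ be as in the theorem. For $\xi=(\xi_i)\in\Xi:=\prod_i(\cO_F/q_i)^\times$, put $n(\xi):=\prod_in_{q_i}(\xi_i)$, and let $\chi(\xi)$ be the product of the Legendre symbols of the $\xi_i$. Write
$$x(t,\xi):=[z_0,\beta(t)n(\xi)].$$
This point lies in $\cU$ by O5. It lies in the same component as $x(t)$, because $n(\xi)$ has reduced norm $1$.

\begin{lemma}\label{twisted}
If $E^d(K)$ is finite, then $\sum_{\xi\in\Xi}\chi(\xi)\,g(x(t,\xi))=0$ for every $t$.
\end{lemma}

\begin{lemma}\label{untwisted}
Put $P_i(T):=-(1-a_{q_i}T+T^2)$, and let $\Gamma_\ell$ act on functions by translation. Then, for every $t$:
$$\sum_{\xi\in\Xi}\lambda g(x(t,\xi))=\Big(\prod_iP_i(\sigma_{q_i})\,u\Big)(t).$$
\end{lemma}

We first show that these two lemmas imply the theorem.

\medskip
{\bf Proof of \ref{twist}:} Suppose that $E^d(K)$ is finite. Let $\tau\in I_\ell$ be given by \ref{euler} for the $\sigma_{q_i}$ and the reductions of the $P_i$ modulo $2$. Represent it by $w\in\cO_{k,\ell}^\times$. The norm of $w$ is a unit at $\ell$, so $x(wt)$ and $x(t)$ lie in the same component. By N1, the function $u':=(\tau-1)u$ has integral values. For the same reason, the numbers
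$$\Delta(t,\xi):=\lambda g(x(wt,\xi))-\lambda g(x(t,\xi))$$
are integral. Since $\chi(\xi)=\pm1$, the two lemmas give
$$\Big(\prod_iP_i(\sigma_{q_i})\,u'\Big)(t)=\sum_\xi\Delta(t,\xi)\equiv\sum_\xi\chi(\xi)\Delta(t,\xi)=0 \pmod 2 .$$
The reduction of $u'$ is therefore killed by $(\tau-1)^{2n}$. It is then also killed by $(\tau-1)^{2^e-1}$, which is equal to $1+\tau+\dots+\tau^{2^e-1}$ in characteristic $2$. In other words, the integral function $(\tau^{2^e}-1)u$ reduces to zero.

So $G$ takes the same value at the reductions of all the points $x(w^{2^ej})\in\cU^0$, $j\in\bZ$. By \ref{euler}, there are more than $\delta$ such points. By O5, their reductions are distinct. This contradicts N2.

\medskip
{\bf Proof of \ref{twisted}:} For $\gamma\in\Theta$, put
$$D_\gamma:=\sum_{\xi\in\Xi}\chi(\xi)\,\varphi\big([z_0,\beta(t)\gamma\, n(\xi)]\big)\in E(k^{ab}).$$
By Shimura's reciprocity law, each element of ${\rm Gal}(k^{ab}/K)$ acts on these points of $Y_c$ through left multiplication by a corresponding $w\in W'$. The components of $w$ away from the $q_i$ act trivially, by the choice of $W'$. At $q_i$, the matrix $\beta(t)$ is diagonal, and the component $(w_{i,1},w_{i,2})$ replaces $\xi_i$ by $\xi_iw_{i,1}/w_{i,2}$. Thus $D_\gamma$ is multiplied by the product of the Legendre symbols of $w_{i,1}w_{i,2}$ modulo $q_i$.

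The same automorphism multiplies $\sqrt d$ by the product of Hilbert symbols $\prod_v(N_{k/F}w_v,d)_v$. The factors at $v\in\Sigma$ are trivial, since $d$ is a square there. At the other primes not dividing $d$, both arguments are units and the residue characteristic is odd, so the factors are trivial too. The factor at $q_i$ is the Legendre symbol above. Hence $D_\gamma$ and $\sqrt d$ transform by the same character, and $D_\gamma\in E^d(K)$. All the $D_\gamma$ are therefore torsion points.

By O3, there are $\gamma_1,\dots,\gamma_\nu\in\Theta$, independent of $\xi$, which describe the fibre of $\Phi$ through $x(t,\xi)$, with $\gamma_1$ corresponding to the point itself. Consequently
$$\sum_\xi\chi(\xi)\,h(x(t,\xi))=\sum_{j=1}^{\nu}(D_{\gamma_1}-D_{\gamma_j})$$
is a torsion point of $E^0$. Its logarithm is zero, and (\ref{log}) gives the result.

\medskip
{\bf Proof of \ref{untwisted}:} Let $q$ be one of the $q_i$, and $\varpi:=\varpi_q$. Let $\sigma$ be the matrix ${\rm diag}(\varpi^{-1},1)$ at $q$, which represents $\sigma_q$. Abbreviate $g([z_0,\beta])$ to $g(\beta)$. The relation $T_qg=a_qg$ at the point $\beta\sigma$ reads
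$$a_q\,g(\beta\sigma)=\sum_{\xi \bmod q}g\Big(\beta\sigma\begin{pmatrix}\varpi&\xi\\0&1\end{pmatrix}\Big)+g\Big(\beta\sigma\begin{pmatrix}1&0\\0&\varpi\end{pmatrix}\Big).$$
As $g$ is invariant under the centre, this can be written
$$\sum_{\xi\neq 0}g(\beta n_q(\xi))=-g(\beta)+a_q\,g(\beta\sigma)-g(\beta\sigma^2).$$
If $\beta$ is diagonal at $q$, then $\beta\sigma=\sigma\beta$. Applying the identity successively at $q_1,\dots,q_n$ proves the lemma, and completes the proof of the theorem.

\section{Congruent elliptic curves over $\bQ$}

On modular curves, Fourier expansions allow us to compare elliptic curves which are not twists of each other. We write $a_i(E)$ for the coefficients of the newform attached to $E$ ([BCDT01]), and $z$ for the parameter at the cusp $\infty$.

\begin{theorem}\label{congr}
Let $E_0$ be an elliptic curve over $\bQ$, $p$ a prime, $\Sigma$ a finite set of primes, and $n\geq 1$. There exist an integer $\fm$ and infinitely many primes $\ell$, and for each of them a number field $K$, such that $E(K)$ is infinite for every elliptic curve $E$ over $\bQ$ which satisfies the following two conditions.

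1. $a_r(E)\equiv a_r(E_0)\bmod p$ for almost all primes $r$.

2. $E$ has at most $n$ primes of bad reduction outside $\Sigma$, and they are $(\fm,\ell)$-admissible.
\end{theorem}

\subsection{Fourier expansions}

Let $E$ have conductor $p^cN$, with $p\nmid N$. Recall that $c\leq 8$. We apply \S\ref{ord} to $Y=X_0(N)$ and to a modular parametrization $\varphi:Y_c\to E$ over $\bQ$. We scale $\omega_E$ so that $\omega=\sum a_i(E)z^i\,dz/z$. Near the cusp, $\Phi$ is the map $z\mapsto z^p$. The function $g_E:=g$ thus has the expansion
$$g_E=\sum_{p\nmid i}\frac{a_i(E)}{i}\,z^i .$$
The reduction of $\cU$ is irreducible. So a function on $\cU$ with integral expansion is bounded by $1$, and its reduction is determined by the reduction of its expansion.

For a prime $r\neq p$, let $V_r$ be the operator $z\mapsto z^r$, induced by the degeneracy maps $X_0(rM)\to X_0(M)$. Put
$$P_{E,r}(T):=1-\frac{a_r(E)}{r}\,T+\frac{\epsilon_r}{r}\,T^2\in\bZ_p[T],$$
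where $\epsilon_r$ is $1$ if $r\nmid N$ and $0$ otherwise. For a finite set $S$ of primes containing $p$, the Euler product gives
$$g_E^S:=\prod_{r\in S,\,r\neq p}P_{E,r}(V_r)\,g_E=\sum_{i\ {\rm prime\ to}\ S}\frac{a_i(E)}{i}\,z^i .$$

\subsection{Evaluation at Heegner points}

{\bf Proof of \ref{congr}:} We may assume that $\Sigma$ contains $p$ and the bad primes of $E_0$. The reduction $G$ of $g^\Sigma_{E_0}$ is a rational function on a curve $X_0(M_0)$ over $\bar\bF_p$, where the prime factors of $M_0$ lie in $\Sigma-\{p\}$. Its expansion begins with $z$, so it is not constant. Let $\delta$ be its degree.

Choose an imaginary quadratic field $k$ in which all primes of $\Sigma$ split, and apply \S\ref{groups} to $W=\hat\cO_k^\times$. Fix $p^e>2n$, then $b$ as in \ref{euler}, then $\fm$ and $\ell$ as in \ref{order}, with $\fm$ divisible by the primes of $\Sigma$. Now $\Gamma_\ell$ is the Picard group of the order $\cO\subset k$ of conductor $\ell$. For $\fa\in\Gamma_\ell$, put $A_\fa:=\bC/\fa^{-1}$. Let $K$ be a number field over which these finitely many curves, their endomorphisms and their $p^{10}$-torsion points are all defined.

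For each split prime $r\neq\ell$, choose an ideal of $\cO$ above $r$. If $M$ is a product of such primes and $p\nmid M$, let $\fn_M$ be the corresponding product of ideals. The Heegner point
$$x_\fa:=(A_\fa,A_\fa[\fn_M])\in X_0(M)$$
lies in $\cU$. The values of a function at these points do not change when the level is raised. On these values, $V_r$ acts as translation by the class of $\fn_r$, which is $\sigma_r^{\pm1}$.

Let $E$ satisfy the two conditions, and suppose that $E(K)$ is finite. Let $Q$ be a set of exactly $n$ admissible primes containing the bad primes of $E$ outside $\Sigma$. Put $S:=\Sigma\cup Q$. All primes of $S$ split in $k$.

We claim that $g_E(x_\fa)=0$ for all $\fa$. Indeed, if $\Phi(y)=\Phi(x_\fa)$, the elliptic curve underlying $y$ is the quotient of $A_\fa$ by a subgroup of $A_\fa[p^2]$. Its level structure is the image of $A_\fa[\fn_N]$, and its canonical subgroup of order $p^c$ is the image of a subgroup of $A_\fa[p^{c+2}]$. So $sy$ is $K$-rational, and $\varphi(sy)$ is torsion. The claim follows from (\ref{log}).

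Therefore $g_E^S(x_\fa)=0$ for all $\fa$. By the first condition, $E[p]$ and $E_0[p]$ have the same semisimplification. Hence $a_i(E)\equiv a_i(E_0)\bmod p$ for all $i$ prime to $S$. The reduction of $g_E^S$ is thus equal to that of $g_{E_0}^S$, which is $\prod_{q\in Q}P_{E_0,q}(V_q)\,G$. Let $u(\fa)$ be the value of $G$ at the reduction of $x_\fa$. We have obtained
$$\prod_{q\in Q}P_{E_0,q}(\sigma_q^{\pm1})\,u=0 .$$
With $\tau$ as in \ref{euler}, we get $(\tau^{p^e}-1)u=(\tau-1)^{p^e}u=0$. So $G$ takes the same value at the reductions of more than $\delta$ points $x_\fa$. These reductions are distinct by O5, and this contradicts the definition of $\delta$.

\section{Potential density}\label{end}

\subsection{Prime values of linear forms}

We use the following theorem. It is due to Green, Tao and Ziegler for $F=\bQ$ ([GT10], [GT12], [GTZ12]), and to Kai in general ([Kai23]).

\begin{theorem}\label{kai}
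Let $F$ be a number field, and $\psi_1,\dots,\psi_n:\bZ^R\to\cO_F$ affine maps. Assume that the linear part of each $\psi_i$ has finite cokernel, even after restriction to the kernel of the linear part of any other $\psi_j$. Assume also that, for each prime number $r$, there is $x\in\bZ^R$ such that all the $\psi_i(x)$ are prime to $r$. Let $\Omega\subset\bR^R$ be non-empty, bounded, open and convex.

Then, as $H\to\infty$, the number of $x\in\bZ^R\cap H\Omega$ such that every $\psi_i(x)$ generates a prime ideal is $\gg H^R/(\log H)^n$.
\end{theorem}

{\bf Proof of \ref{main}:} In the first case, let $F$ be a totally real field over which $E$ and the $L_i$ are defined, enlarged as in \ref{twist}. In the other cases, let $F=\bQ$. After changing coordinates and rescaling the $L_i$, we may assume that
$$L_i=x_0+\theta_{i1}x_1+\dots+\theta_{im}x_m,\qquad\theta_{ij}\in\cO_F .$$
In the first two cases, the rescaling only replaces $E$ by a constant twist.

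There exist $\fm$, $\ell$ and $K$ such that $\cE_x(K)$ is infinite whenever $x\in\cO_F^{m+1}$ and the $L_i(x)$ are $(\fm,\ell)$-admissible and generate distinct ideals. In the first case, this is \ref{twist}. In the other two, $\cE$ extends to an elliptic scheme over the complement of the hyperplanes in $\bP^m_{\bZ}$, away from a finite set $\Sigma$ of primes. So the bad primes of $\cE_x$ outside $\Sigma$ are among the $L_i(x)$. In the second case, we apply \ref{congr} with $p=2$ and $E_0=E$. In the third, a multiple of the torsion section has prime order $p$. Every fibre over $V(\bQ)$ then satisfies $a_r\equiv 1+r\bmod p$ for almost all $r$, and we apply \ref{congr} with any one of these fibres as $E_0$.

It remains to see that such points $x$ are Zariski dense. Choose $q_0\in\cO_F$ which is congruent to $1$ modulo $\fm$ and is not a square modulo $\ell$. We restrict $x$ to the class of $(q_0,0,\dots,0)$ modulo $\fm\ell$, which is a translate of a lattice of rank $R=(m+1)[F:\bQ]$. On this class, $L_i(x)\equiv q_0 \bmod \fm\ell$ for all $i$.

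The first hypothesis of \ref{kai} holds because the $L_i$ are pairwise non-proportional. For the second, take $x\equiv(1,0,\dots,0)$ modulo the primes above $r$ which do not divide $\fm\ell$. Let $\Omega$ be a small ball around $(1,0,\dots,0)$ on which $1/2<L_i<2$ at every real place. We obtain $\gg H^R/(\log H)^n$ points $x\in H\Omega$ at which all the $L_i(x)$ are admissible.

If $L_i(x)$ and $L_j(x)$ generate the same ideal, their quotient is a unit with bounded conjugates. For $i\neq j$, this confines $x$ to finitely many hyperplanes. Finally, the cone over any hypersurface of $\bP^m$ contains only $O(H^{R-[F:\bQ]})$ points of $\cO_F^{m+1}\cap H\Omega$. The remaining points are therefore Zariski dense in $\bP^m$, and $\cE(K)$ is Zariski dense in $\cE$.

\subsection{Arbitrary singular fibres}

{\bf Proof of \ref{schinzel}:} Choose coordinates so that the singular fibres lie over the zeros of distinct irreducible forms $D_1,\dots,D_n\in\bZ[x_0,x_1]$, monic in $x_0$. As in the third case above, \ref{congr} provides $\fm$, and an arbitrarily large prime $\ell$ with a field $K$. It suffices to find infinitely many points $(x_0:x_1)$ at which all the $D_i(x_0,x_1)$ are admissible.

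We may assume that $\fm$ is divisible by every prime up to the degree of $\prod D_i$. If $\ell$ is large, Weil's bound for character sums gives $\xi\in\bF_\ell$ such that no $D_i(\xi,1)$ is a square. Fix $x_1$ with $x_1\equiv0\bmod\fm$ and $x_1\equiv1\bmod\ell$. Let $x_0$ run through the progression $x_0\equiv1\bmod\fm$, $x_0\equiv\xi\bmod\ell$. On it, the values $D_i(x_0,x_1)$ satisfy the required congruences. Their product has no fixed prime divisor: this is clear for the primes dividing $\fm\ell$, and the other primes exceed its degree. By Schinzel's hypothesis, these values are simultaneously prime for infinitely many $x_0>0$.

\begin{remark}
Primality is more than the argument needs. Theorem \ref{congr} only requires values with a bounded number of prime factors, each of them admissible. We do not know how to produce such values for an irreducible form of large degree. This is why, in the first case of \ref{main}, we work over the splitting field of $d$. That field must be totally real for Shimura curves to be available.
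\end{remark}

\begin{question}
Are the rational points of $S_d$ potentially dense when $d$ has non-real roots? Can Heegner points be used on special elliptic surfaces without a section, and in particular on those which have multiple fibres?
\end{question}

\section{Bibliography}

\noindent
[BCJW26] F. Bartsch, F. Campana, A. Javanpeykar, O. Wittenberg. The Weakly Special Conjecture contradicts orbifold Mordell, and hence the abc conjecture. arXiv:2410.06643.

\noindent
[BDP13] M. Bertolini, H. Darmon, K. Prasanna. Generalized Heegner cycles and $p$-adic Rankin $L$-series. Duke Math. J. 162 (2013).

\noindent
[BT00] F. Bogomolov, Yu. Tschinkel. Density of rational points on elliptic $K3$ surfaces. Asian J. Math. 4 (2000).

\noindent
[BCDT01] C. Breuil, B. Conrad, F. Diamond, R. Taylor. On the modularity of elliptic curves over $\bQ$: wild $3$-adic exercises. J. Amer. Math. Soc. 14 (2001).

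\noindent
[BP09] A. Buium, B. Poonen. Independence of points on elliptic curves arising from special points on modular and Shimura curves, II: local results. Compos. Math. 145 (2009).

\noindent
[C04] F. Campana. Orbifolds, special varieties and classification theory. Ann. Inst. Fourier 54 (2004).

\noindent
[C05] F. Campana. Fibres multiples sur les surfaces: aspects g\'eom\'etriques, hyperboliques et arithm\'etiques. Manuscripta Math. 117 (2005), 429-461.

\noindent
[Car86] H. Carayol. Sur la mauvaise r\'eduction des courbes de Shimura. Compos. Math. 59 (1986).

\noindent
[CSS98] J.-L. Colliot-Th\'el\`ene, A. Skorobogatov, P. Swinnerton-Dyer. Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points. Invent. Math. 134 (1998).

\noindent
[CV07] C. Cornut, V. Vatsal. Nontriviality of Rankin-Selberg $L$-functions and CM points. In: $L$-functions and Galois representations. London Math. Soc. Lecture Note Ser. 320 (2007).

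\noindent
[GT10] B. Green, T. Tao. Linear equations in primes. Ann. of Math. 171 (2010).

\noindent
[GT12] B. Green, T. Tao. The M\"obius function is strongly orthogonal to nilsequences. Ann. of Math. 175 (2012).

\noindent
[GTZ12] B. Green, T. Tao, T. Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. Ann. of Math. 176 (2012).

\noindent
[GV00] R. Greenberg, V. Vatsal. On the Iwasawa invariants of elliptic curves. Invent. Math. 142 (2000).

\noindent
[Kai23] W. Kai. Linear patterns of prime elements in number fields. arXiv:2306.16983.

\noindent
[Kat73] N. Katz. $p$-adic properties of modular schemes and modular forms. Lecture Notes in Math. 350 (1973).

\noindent
[KM85] N. Katz, B. Mazur. Arithmetic moduli of elliptic curves. Ann. of Math. Studies 108 (1985).

\noindent
[KP24] P. Koymans, C. Pagano. Hilbert's tenth problem via additive combinatorics. arXiv:2412.01768.

\noindent
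[KL19] D. Kriz, C. Li. Goldfeld's conjecture and congruences between Heegner points. Forum Math. Sigma 7 (2019).

\noindent
[LZZ18] Y. Liu, S. Zhang, W. Zhang. A $p$-adic Waldspurger formula. Duke Math. J. 167 (2018).

\noindent
[Nek09] J. Nekov\'a\v r. On the parity of ranks of Selmer groups IV. With an appendix by J.-P. Wintenberger. Compos. Math. 145 (2009).

\noindent
[OAI26] OpenAI. Vojta's conjecture and strong Bombieri-Lang. Preprint, December 2026.

\noindent
[R93] D. Rohrlich. Variation of the root number in families of elliptic curves. Compos. Math. 87 (1993).

\noindent
[S72] J.-P. Serre. Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques. Invent. Math. 15 (1972).

\noindent
[T14] Y. Tian. Congruent numbers and Heegner points. Cambridge J. Math. 2 (2014).

\noindent
[U17] D. Ulmer. Rational curves on elliptic surfaces. J. Algebraic Geom. 26 (2017).

\noindent
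[YZZ13] X. Yuan, S. Zhang, W. Zhang. The Gross-Zagier formula on Shimura curves. Ann. of Math. Studies 184 (2013).

\end{document}
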